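# Periods at the boundary of chaos, snowflakes in the disc and Tresser's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an area-contracting $C^r$ embedding of a disc into its interior, $r>1$. Denote by $P(f)$ its set of periods and by $h(f)$ its topological entropy. We prove that the following statements are equivalent:

1. $P(f)$ is finite;
2. some iterate of $f$ fixes every chain recurrent point;
3. there is $m$ such that $g^m$ fixes every recurrent point of every embedding $g$ which is $C^1$-close to $f$.

We also show that if $h(f)=0$, then half of every large period is again a period. Together these results imply that every such $f$ on the boundary of zero entropy has cycles of periods $m2^k$ for some $m$ and all $k\ge0$. This proves the conjecture of C. Tresser on doubling cascades, with no genericity assumption and no assumption on stable manifolds.

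## 0. Introduction

Let $D\subset\mathbb R^2$ be a closed disc with smooth boundary. Call an embedding $f:D\to\operatorname{int}D$ *dissipative* if it is of class $C^r$ for some $r>1$ and $|\det Df|<1$ everywhere. Call a set $\{m2^k:k\ge0\}$ a *cascade*. Say that $f$ lies on the *boundary of chaos* if $h(f)=0$ and $f$ is a $C^1$-limit of embeddings with positive entropy.

For interval maps the passage to positive entropy is understood through the theorems of Sharkovskii [Sh], Misiurewicz [M] and Block and Hart [BH].

**Theorem [Sh, M, BH].** *If a $C^1$ interval map has zero entropy and is a $C^1$-limit of maps with positive entropy, then its set of periods is $\{1,2,4,\dots\}$.*

In 1983 Tresser proposed that dissipation forces the same behavior in dimension two (see [GT], [CPT]). We give the conjecture in the form of [CP2].

**Tresser Conjecture.** *Generically, the set of periods of a dissipative map on the boundary of chaos contains a cascade.*

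Crovisier, Pujals and Tresser [CPT] proved this for *mildly dissipative* maps. These are the maps for which the stable manifold of almost every point, for every ergodic measure other than a sink, cuts $D$ in two. The class was introduced in [CP1]. It contains the Hénon maps with Jacobian of modulus less than $1/4$, but a single saddle connection takes a map out of it. The general case is recorded as open in [Be, §3.2].

We prove the conjecture for every dissipative map. The main result shows that entropy cannot appear while the periods stay bounded.

**Theorem 1.** *For a dissipative map $f$ the following statements are equivalent:*

1. *$P(f)$ is finite;*
2. *some iterate of $f$ fixes every chain recurrent point;*
3. *there is $m$ such that, for every embedding $g$ sufficiently $C^1$-close to $f$, all recurrent points of $g$ are fixed by $g^m$.*

To obtain the cascade we also need the following.

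**Theorem 2.** *If $f$ is dissipative and $h(f)=0$, then there is $n_0$ such that every $N\in P(f)$ with $N>n_0$ is even and $N/2\in P(f)$.*

Here are the consequences.

**Corollary 1.** *If a dissipative map lies on the boundary of chaos, then its set of periods is the union of a finite set and of finitely many cascades, and at least one cascade is present.*

This is the conclusion obtained in [CPT] under mild dissipation. The original wording of the conjecture also suggests that generically there is only one cascade. We do not address that point.

**Corollary 2.** *The dissipative maps whose set of periods contains a cascade form a $C^1$-closed subset of the set of dissipative maps.*

The next corollary is a planar version of Coppel's theorem [Co].

**Corollary 3.** *If $f$ is dissipative and $P(f)$ is finite, then every orbit converges to a cycle. If $f$ has only one periodic point $p$, then $\bigcap_n f^n(D)=\{p\}$.*

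The method comes from Blokh's work on tree maps [B]. He shows that a cycle of a zero entropy tree map is a *snowflake*: it splits into nested blocks, and the sub-blocks of a block surround a connected set. Three sub-blocks need a branch point, so in a finite tree all but boundedly many levels are doublings.

We have no tree, but the discs $f^n(D)$ have exponentially small area. Say, informally, that $y$ is *between* $x$ and $z$ if the $f^n$-image of every path from $x$ to $z$ has to pass by $f^ny$ when $n$ is large. In Section 2 we show that this relation orders long chains of points, whether or not stable manifolds cut the disc. The chains play the part of the edges of a tree, and Blokh's argument applies to the last level of the snowflake.

This works away from periodic points. In Section 3 we treat orbits which come close to a periodic point, using the theory of Le Calvez and Tal [LT] and an analysis of tangencies in the manner of Gavrilov and Shilnikov [GS]. In Section 4 we prove the theorems. The general plan there (a closing lemma, then absence of cycles) is that of [CPT].

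## Notation

$f$ is a dissipative map and $\gamma\in(0,1]$ is a Hölder exponent of $Df$;

$b<1$ is a bound for $|\det Df|$;

$L\ge1$ is a bound for $\|Df\|$, $\|Df^{-1}\|$ and the Lipschitz constant of $f$;

$T_n=f^n(D)$ and $\Lambda=\bigcap_nT_n$;

$\alpha(x)$ and $\omega(x)$ are the limit sets of $x$;

a *sink* is a cycle with both multipliers inside the unit circle.

## 1. Preliminary lemmas

We extend $f$ to a diffeomorphism of the sphere by attaching a repelling disc with fixed point $\infty$. This does not change the entropy. A cycle in $D$ which is not a sink has real multipliers with $|\lambda|<1\le|\sigma|$.

We use the following known results.

**(K)** (Katok [K].) An ergodic measure with two negative exponents is carried by a sink. If there is a non-atomic ergodic measure with exponents of opposite signs, in particular if $h(f)>0$, then $f$ has a horseshoe. In that case $h(f)>0$ and $P(f)$ contains all multiples of some integer.

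**(LT)** (Le Calvez and Tal [LT, Theorems A and G, Corollary C, Proposition F].) Consider orientation preserving homeomorphisms having zero entropy on all compact invariant sets. Here "recurrent" means forward or backward recurrent.

- (a) On the sphere, a non-fixed recurrent point lies in an invariant open annulus without fixed points, on which the map is isotopic to the identity.
- (b) On an open annulus, for a map isotopic to the identity, a recurrent point has a rotation number. It is not an integer if the map has no fixed point.
- (c) Two recurrent points of the annulus have the same rotation number if every neighborhood of either one has a forward image meeting any given neighborhood of the other.

**Lemma 1.** *Any two subcontinua of $\Lambda$ have connected intersection. In particular, $\Lambda$ contains no Jordan curve.*

*Proof.* A bounded complementary component of a subcontinuum of $\Lambda$ would lie in every disc $T_n$, while the area of $T_n$ tends to $0$. So no subcontinuum of $\Lambda$ separates the plane, and Janiszewski's theorem applies. ∎

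**Lemma 2.** *Let $\mathcal P$ be a non-empty family of paths, and let $T\in\mathbb N$, $d>0$. Suppose that each path of $\mathcal P$ has two subpaths at distance at least $d$ from each other, each mapped to a member of $\mathcal P$ by some $f^t$ with $1\le t\le T$. Then $h(f)>0$.*

*Proof.* Applying the hypothesis $k$ times gives $2^k$ points which are $(kT,d)$-separated. ∎

The next lemma is the index argument of [CMY].

**Lemma 3.** *If $N>1$, $N\in P(f)$ and $N/2\notin P(f)$, then some cycle of period $N$ is not a sink.*

*Proof.* Suppose the contrary. Take $F$ which is $C^1$-close to $f$ and such that all fixed points of $F^N$ are hyperbolic. The only possible multipliers of $f$ on the unit circle are $\pm1$. Hence near a point of $f$-period $d$, the fixed points of $F^N$ have period $d$, or have period $2d$ and a multiplier close to $+1$. So the cycles of $F$ of period $N$ are sinks, there is at least one, and no cycle of period $N/2$ has a multiplier less than $-1$.

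All Lefschetz numbers $\mathcal L(F^d)$ equal $1$, so $\sum_{d|N}\mu(N/d)\mathcal L(F^d)=0$, where $\mu$ is the Möbius function. Compute this sum by fixed point indices. A hyperbolic point contributes only if it has period $N$, or has period $N/2$ and a multiplier less than $-1$. Thus the sum is the number of points of period $N$,which is positive. This is a contradiction. ∎

Let us describe the local picture. Let $p$ be a fixed point of an iterate $g$, with multipliers $0<\lambda<1\le\sigma$. There are arbitrarily small $C^1$ charts at $p$, containing $[-1,1]^2$ and its image, in which
$$g(u,v)=(\phi(u),\psi(u,v)),\qquad |\phi(u)|\le\sigma_1|u|,\qquad \mu_0\le\psi(u,v)/v\le\mu_1 .$$
Here $\phi$ is increasing, $0<\mu_0\le\mu_1<1<\sigma_1$ and $\mu_1\sigma_1<1$. The line $v=0$ is a center-unstable curve and the lines $u=\mathrm{const}$ are strong stable leaves [HPS]. This foliation is $C^1$ because it has codimension one and $Dg$ is Hölder.

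Call a side of the line $u=0$ *unstable* if $|\phi(u)|>|u|$ for all small $u$ on that side. We then take the chart so small that this holds up to $|u|=1$. Each of the two open quadrants on an unstable side is called a *corner*. After a change of signs a corner is $Q=(0,1)^2$. It is bounded by initial parts of two invariant rays: the *branch* $\Gamma\subset\Lambda$, generated by $(0,1)\times\{0\}$, and the stable ray $\Sigma$, generated by $\{0\}\times(0,1)$.

On a side which is not unstable, $p$ has arbitrarily small forward invariant one-sided neighborhoods, in which all orbits converge to fixed points. Therefore:

**(∗)** *A point close to $p$ either has its forward orbit near $p$ and converging to a fixed point, or has its backward orbit near $p$ on a branch, or lies in a corner.*

A *passage* is a maximal run of consecutive points of an orbit in $Q$. Its first point is an *entry*; it satisfies $v\ge\mu_0$. The coordinate $u$ of the entry is called its *depth*, so a small depth means a long passage. The coordinate $v$ of a point is its *height*. A point of $Q$ of small height belongs to a passage of small depth.

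If an orbit starts at $(u,v)\in Q$ and has $t$ points in $Q$ before leaving, the last one of height $H$, then
$$t\log\sigma_1\ge\log(1/u),\qquad H\le\mu_1^{t-1}.\tag{1}$$
In particular $H\le Cu^\nu$ with $\nu>1$.

**Lemma 4.** *Let $f$ preserve orientation and $h(f)=0$. Let an iterate $g$ fix a point $z$ with positive multipliers, and let $\xi$ be a tangent half-line at $z$ fixed by $Dg$. Suppose that $w$ is forward or backward recurrent, and that there are pieces of $g$-orbits which pass arbitrarily near $w$ and whose two ends tend to $z$ in the direction $\xi$. Then $gw=w$.*

*Proof.* Suppose not, and take the annulus $A\ni w$ given by (LT)(a). One complementary component of $A$ contains $\infty$. The other is an invariant non-separating plane continuum, so it contains a fixed point $p$ by [CL]. By (LT)(b) the rotation number of $w$ in $A$, and hence in $\mathbb R^2\setminus\{p\}$, is not an integer.

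If $z\ne p$, this contradicts (LT)(c), since $z$ has an integer rotation number. If $z=p$, blow $z$ up to its circle of directions. Attach an open collar, on which the map is the product of the circle map and the identity. This creates no entropy. Now (LT)(c), applied to $w$ and the fixed point $\xi$, gives the same contradiction. ∎

## 2. Trees and snowflakes in the disc

For $x,y\in D$ let $\rho_n(x,y)$ be the infimum of $\operatorname{diam}f^n(E)$ over all paths $E$ in $D$ from $x$ to $y$. This metric gives the usual topology, and its open balls $B_n(y,\eta)$ are path connected. Moreover,
$$\rho_n(x,y)\ge|f^nx-f^ny|,\qquad \rho_n(fx,fy)\le L\rho_n(x,y).$$

Put $s=2+4/\gamma$ and fix $\varepsilon>0$ with $be^{(2s+2)\varepsilon}<1$. Call $y\in\Lambda$ *$A$-regular* if for some tangent line $\ell$ at $y$ the numbers $C_n=|\det Df^n(y)|/\|Df^n(y)|_\ell\|$ satisfy
$$A^{-1}e^{-\varepsilon n}\le C_n\le Ae^{\varepsilon n}\qquad(n\ge0).$$

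**Lemma 5.** *For every $A$ there is $\delta>0$ such that each $A$-regular point $y$ lies on a curve $W(y)$ with the following properties.*

1. *$W(y)$ is a graph of slope at most $1/100$ over the segment of $\ell$ of radius $100\delta$ about $y$.*
2. *$|f^nx-f^ny|\to0$ for $x\in W(y)$.*
3. *If $x,z$ are $\delta$-close to $y$ and lie on different sides of $W(y)$, then for every $\eta>0$ and all large $n$, every path from $x$ to $z$ meets $B_n(y,\eta)$.*

*Proof.* **Step 1.** *Charts along the orbit.*

Put $y_n=f^ny$. Use orthonormal frames at $y_n$ whose second vector spans $Df^n(\ell)$. Then $Df(y_n)$ is triangular, with diagonal entries $c_n>0$ and $d_n$, where $c_0\cdots c_{n-1}=C_n$ and $|c_nd_n|\le b$. For small $h>0$ put
$$w_n=h^{1+\gamma/2}C_ne^{-(s+1)\varepsilon n},\qquad h_n=h\max_{0\le j\le n}\Big(e^{-s\varepsilon j}\prod_{i=j}^{n-1}e^{\varepsilon}|d_i|\Big).$$
Since $\prod_{i=j}^{n-1}|d_i|\le b^{n-j}C_j/C_n$, we have
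$$he^{-s\varepsilon n}\le h_n\le A^2he^{-(s-2)\varepsilon n},\qquad h_{n+1}\ge e^{\varepsilon}|d_n|h_n .$$
Hence $w_n/h_{n+1}$ and $h_n^{1+\gamma}/w_{n+1}$ are $O(h^{\gamma/2})$, uniformly in $n$.

Rescale the rectangle $R_n=[-w_n,w_n]\times[-h_n,h_n]$ about $y_n$ to $[-1,1]^2$, with coordinates $(U,V)$. In these coordinates $f$ is $O(h^{\gamma/2})$-close in $C^1$ to a diagonal map with entries $e^{(s+1)\varepsilon}$ and $e_n$, where $|e_n|\le e^{-\varepsilon}$.

Fix a small $h$, depending only on $A$ and $f$. The graph transform [KH, §6.2] gives almost vertical curves $W_n\subset\{|U|\le1/10\}$ which pass through $y_n$, cross $R_n$, and satisfy $fW_n\subset W_{n+1}$. Write $R_n^\pm$ for the closed parts of $R_n$ to the right and left of $W_n$. Then $fR_n^\pm$ lies on the corresponding side of $W_{n+1}$, inside a strip $|V|<1-\theta$, where $\theta>0$ is fixed. Put $W(y)=W_0$. This gives (1) and (2).

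The proportion of the area of $R_n$ occupied by $T_n$ is at most $\mathrm{const}\cdot(be^{(2s+2)\varepsilon})^n$. So it is less than $\theta/4$ for $n\ge n_1$, where $n_1$ depends only on $A$ and $f$.

**Step 2.** *Let $\delta$ be small and let $E$ be a path from $x$ to $z$. Then for every $n$ there are points $a_n^\pm\in f^nE$ which are joined to $y_n$ by paths $P_n^\pm\subset T_n\cap R_n^\pm$.*

For $n\le n_1$ use the images of short paths from $y$ to $x$ and $z$. Let $n\ge n_1$, and let us construct $a_{n+1}^+$. The point $a_{n+1}^-$ is obtained symmetrically.

By the theorems of Fubini and Sard there is $c\in[1/2,1]$ such that the segment $U=c$ of $R_{n+1}$ is transverse to $\partial T_{n+1}$ and meets $T_{n+1}$ in length less than $\theta$. So it has a subsegment $J$ which crosses the strip $|V|\le1-\theta$ and has its ends outside $T_{n+1}$. Then $J\cap T_{n+1}$ is a finite union of crosscuts of the disc $T_{n+1}$.

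Follow $fP_n^+$ from $y_{n+1}$ until it first meets one of these crosscuts, say $J_1$. There are two cases.

- Suppose that $fa_n^+$ lies on $J_1$ or is separated from $y_{n+1}$ by $J_1$. The path $fP_n^-$ misses $J$, so $f^{n+1}E$, which contains both points $fa_n^\pm$, must meet $J_1$. Take $a_{n+1}^+\in f^{n+1}E\cap J_1$.
- Otherwise the path leaves $J_1$ for the last time on its left side. Replace the part between the first and last visits by a subarc of $J_1$, and continue along the path.

After finitely many repetitions we either stop in the first case, or reach $fa_n^+$ and take it as $a_{n+1}^+$. The path constructed stays in $T_{n+1}\cap R_{n+1}^+$. This proves Step 2.

Since $\operatorname{diam}R_n\to0$, statement (3) follows. ∎

Divide the $A$-regular points into *cells*, in each of which the mutual distances are less than $\delta$ and the lines $\ell$ make angles less than $1/100$. The number of cells depends only on $A$ and $f$.

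Pairwise non-asymptotic points of one cell have disjoint curves $W(y)$, so they are linearly ordered. We call such an ordered set a *chain*. Lemma 5(3) applies whenever $x<y<z$ in a chain.

The following proposition says that the last level of the snowflake is a doubling.

**Proposition 1.** *Let $f$ preserve orientation and $h(f)=0$. Let $K\subset\Lambda$ be a compact invariant set without periodic points. Suppose that a cycle $O$ is not a sink, lies close enough to $K$, and has a large enough period $N$. Then $N$ is even and $N/2\in P(f)$.*

*Proof.* **Step 1.** *There is $B$, independent of $O$, such that $B$ chains cover at least $0.9N$ points of $O$.*

By (K) no invariant measure on $K$ has a positive exponent. Hence, by [S], there is $k$ with $\|Df^k\|\le e^{k\varepsilon/9}$ near $K$. On $O$ take for $\ell$ the eigenline of the smaller multiplier.

The function $\frac1k\log C_k$ on $O$ is at most $\varepsilon/9$ and has a non-negative mean. By the Pliss lemma [P], its Birkhoff sums are at least $-\varepsilon n$ for all $n$ at no fewer than $0.9N$ points. These sums differ from $\log C_n$ by a bounded amount. So these points are $A$-regular, with $A$ independent of $O$. Let $B$ be the number of cells.

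Now identify $O$ with $\mathbb Z/N$, so that $f$ adds $1$. Let $\Delta$ be the least distance between points of $O$. Pass to a subsequence of indices $n$ along which all the numbers
$$\sup_E\ \min_{x\in E}\rho_n(f^tx,y)\qquad(t\ge0,\ \ a,c,y\in O)$$
converge, where $E$ runs over the paths from $a$ to $c$. If the limit is $0$ and $y\notin\{f^ta,f^tc\}$, say that $y$ *splits* the pair $(a,c)$ at time $t$. If $t=0$, say that $y$ is *between* $a$ and $c$. Three properties follow.

- (i) For fixed $y$, the relation "$y$ is not between $a$ and $c$" is an equivalence relation on $O\setminus\{y\}$. Call its classes the *sides* of $y$.
- (ii) We cannot have both $y$ between $a$ and $y'$, and $y'$ between $a$ and $y$. To see this, follow a path from $a$ until it first comes $\rho_n$-near $y$ or $y'$, and finish it at that point.
- (iii) In a chain, the middle one of three points is between the other two.

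Call a pair of distinct points *rigid* if it is never split. If $(a+1,c+1)$ is split at time $t$, then $(a,c)$ is split at time $t+1$. So rigidity depends only on $c-a$.

**Step 2.** *There is a rigid pair.*

(For splitting arguments of this kind on trees compare [AJM].) Suppose not. Then every pair is split at some time $t\in[1,T]$, for a suitable $T$. Take $\eta$ with $L^{3T}\eta<\Delta/4$, and take a large $n$ from our subsequence.

Let $E$ be a path whose ends are within $\rho_n$-distance $L^{2T}\eta$ of distinct points $a,c\in O$. Let $y$ split $(a,c)$ at time $t$. The ends of $E$ lie in different components of $\{x:\rho_n(f^tx,y)>\eta/2\}$. Let $E'$ be the part of $E$ before $\rho_n(f^tx,y)$ first equals $\eta$, and let $E''$ be the part after it last equals $\eta$.

Then $E'$ and $E''$ lie in disjoint compact sets, taken from a finite list. The path $f^tE'$ approximately joins $f^ta$ to $y$, and $f^tE''$ approximately joins $y$ to $f^tc$. At the new ends the error is only $\eta$.

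Let $\mathcal P$ consist of the paths whose ends are within $L^T\eta$ of two distinct points of $O$. For $E\in\mathcal P$ do the above operation twice, keeping the second part of $f^tE'$ and the first part of $f^tE''$. Both ends of each kept part are new, so the images of these parts belong to $\mathcal P$. By Lemma 2, $h(f)>0$, a contradiction.

**Step 3.** *Let $d\ne0$ and suppose that, for every $a$, no point is between $a$ and $a+d$. If $N$ is large, then $d=N/2$.*

Let $q$ be the order of $d$. A coset of $\langle d\rangle$ is a cycle of pairs $(a,a+d)$, and it stays connected when one point is removed. So by (i) no point is between two points of one coset. By (iii) a coset meets each chain in at most two points.

Assume $q\ge3$. Call a point *inner* if it belongs to one of the $B$ chains and is not an end of it. Call a coset *rich* if it has at least three inner points.

Let $Z$ be a rich coset with inner points $y_1,y_2,y_3$. Each $y_i$ is between the ends of its chain, so some end $e_i$ lies in a side $D_i$ of $y_i$ which misses $Z$. By (ii) the sets $D_1,D_2,D_3$ are pairwise disjoint.

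Suppose that another rich coset $Z'$, with data $y_i',D_i'$, has the same triple $(e_1,e_2,e_3)$. The coset $Z'$ lies in one side of each $y_i$, so it meets at most one $D_i$. Likewise $Z$ meets at most one $D_i'$. Hence for some $i$ we have $y_i'\notin D_i$ and $y_i\notin D_i'$. This contradicts (ii) for the points $e_i,y_i,y_i'$.

So there are at most $(2B)^3$ rich cosets, each with at most $2B$ inner points. The other cosets contain at most $2N/3$ inner points in all. Thus $0.9N-2B\le 2N/3+(2B)^4$, which is false for large $N$. This proves Step 3.

By Steps 2 and 3, $N$ is even and all pairs $(a,a+N/2)$ are rigid.

**Step 4.** *The rigid pairs are joined by arcs which $f$ permutes up to isotopy.*

Fix a small $\eta$ and let $n$ be large in our subsequence. Call an arc from $a$ to $a+N/2$ *good* if it misses the balls $B_n(y,\eta)$ about all other points of $O$.

Two good arcs with the same ends are isotopic relative to $O$. Indeed, suppose that a bounded complementary component of their union contains another point $y\in O$. The $f^n$-image of this component lies in $T_n$, so it contains no round disc of radius $\eta/2$ when $n$ is large. Then $y$ is $\rho_n$-closer than $\eta$ to one of the arcs, which is impossible. So both arcs lie in a disc containing only two points of $O$, and they are isotopic there.

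The closed sets $\{x:\rho_n(fx,fy)\le L\eta\}$, for $y\in O\setminus\{a,a+N/2\}$, are pairwise disjoint. By rigidity none of them separates $a$ from $a+N/2$. Since $D$ is a disc, neither does their union. An arc which avoids them is good, and so is its image. Thus $f$ permutes the isotopy classes $I_a$ of good arcs.

**Step 5.** *$N/2\in P(f)$.*

(This is Nielsen's argument; compare [GST].) Give $\mathbb R^2\setminus O$ a complete hyperbolic metric of finite area. Lifts of $f$ extend to the circle at infinity [HT]. The map $f^{N/2}$ reverses $I_a$, so it has a lift $G$ which exchanges the ends $\zeta,\zeta'$ of a lift of $I_a$. Then $G$ has no fixed point on the circle, so it has one in the open disc. This point projects to a fixed point $p$ of $f^{N/2}$.

Suppose that $N/2\notin P(f)$. Then $p$ has period $e=N/(2q)$ with $q\ge2$, and $G=F^q$ for a lift $F$ of $f^e$. The $F$-orbit of $\zeta$ has period $2q$, and it is ordered on the circle like an orbit of a rotation. So the pairs $\{\zeta,\zeta'\}$ and $\{F\zeta,F\zeta'\}$ are linked. Hence any representatives of $I_a$ and $I_{a+e}$ intersect. By Step 4 this is true for all $a$. One value of $e$ occurs for infinitely many $n$.

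Choose representatives as follows. Take a subarc of a good arc which joins the $\eta/3$-balls about its ends and misses their interiors. Complete it inside the $\eta/2$-balls about the ends. Two such representatives can meet only in their middle parts. This gives a path from $a$ to $a+e$ which misses the $\eta/3$-balls about all other points of $O$.

So no point is between $a$ and $a+e$, for any $a$. Since $e\ne N/2$, this contradicts Step 3. ∎

The same chains give a closing lemma. For mildly dissipative maps it is due to [CP1], and the combinatorial part below goes back to [CH].

**Proposition 2.** *Suppose that all periodic points of $f$ are fixed, and that those which are not sinks have positive multipliers. Then every minimal set is a fixed point.*

*Proof.* Let $M$ be an infinite minimal set, with an ergodic measure on it. By (K) the larger exponent is $0$. So for some $A$ a cell contains a set $R\subset M$ of positive measure.

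In a local chart, the segment of the line $v=0$ between two fixed points is invariant, and its orbits converge to fixed points. So the fixed points of $f$ are covered by finitely many invariant continua $J_1,\dots,J_m$ disjoint from $M$.

Distinct points of an orbit in $M$ are not asymptotic, so the returns of this orbit to $R$ form a chain. Record the position of $W(y)$ on a fixed transversal. By Poincaré recurrence, for a typical orbit each recorded position is a limit of later ones. So this chain contains $m+1$ triples
$$a,\qquad a'=f^ka,\qquad a''=f^la'\qquad(k,l\ge1),$$
with $a''$ between $a$ and $a'$, which occupy disjoint intervals of the chain. It also contains points $y_-,y_+$ lying on the two sides of all these triples.

Take $\eta$ small and then $n$ large. By Lemma 5, for each point $y$ of the triples, $B_n(y,\eta)$ separates $y_-$ from $y_+$. So $B_n(y,3\eta)$ contains a component $X_y$ of a regular level set of a smooth function which also separates them. It is not a circle, since its $f^n$-image would then bound a small disc containing $f^ny_-$ or $f^ny_+$. So $X_y$ is a crosscut of $D$.

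These crosscuts are disjoint. By Lemma 5(3) they are ordered as in the chain. They miss every $J_i$, because $f^nJ_i=J_i$ is far from $M$. Hence for one triple, say with $a<a''<a'$, the region between $X_a$ and $X_{a'}$ contains no periodic point.

Let $1\le t\le kl$, and let $y$ be a point of this triple. The set $f^tX_y$ lies in a small ball about $f^ty$, and this ball misses $X_y$. So $f^t$ moves $X_y$ entirely to the left or to the right. The direction is the same for the three crosscuts. Otherwise the Poincaré–Miranda theorem would give a fixed point of $f^t$ between two of them.

The map $f^k$ moves $X_a$ to the right. If $f^{jk}$ moves $X_{a'}$ to the right, then $f^{(j+1)k}X_a$, which is near $f^{jk}a'$, lies to the right of $X_{a'}$ and so of $X_a$. By induction $f^{kl}$ moves the crosscuts to the right. The same argument, with $f^l$ and the points $a',a''$, shows that $f^{kl}$ moves them to the left. This is a contradiction. ∎

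## 3. Returns to a corner

A *$\tau$-return* to a corner is a piece of orbit which starts at an entry $x$ of this corner and ends at a later entry $x'$ of it, with $u(x)\le u(x')\le\tau$.

**Proposition 3.** *Let $f$ preserve orientation and $h(f)=0$. Let an iterate $g_0$ fix a point $z$ with multipliers $0<\lambda<1\le\sigma$, and put $g=g_0^2$. Then for each corner at $z$ there is $\tau>0$ such that $g$ has no $\tau$-return to it.*

*Proof.* Suppose that there are $\tau_k$-returns with $\tau_k\to0$. Extend each one through its last passage. Let $K$ be the set of limits of their points at times whose distance from both ends tends to infinity. It is compact and $g$-invariant, and $K\subset\Lambda$.

**Step 1.** *Recurrent points of $K$ are fixed. There are finitely many of them, and near them $K$ lies in the closed corners.*

The first and last passages contain points tending to $z$ along the direction of the branch. By Lemma 4, every forward or backward recurrent point of $K$ is fixed by $g_0$.

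Let $p\in K$ be fixed. The approximating pieces go through the corner at $z$ both before and after they come near $p$. So $p$ is not a sink, its $g$-multipliers are positive, and the first two cases of (∗) are excluded. Thus near $p$ the set $K$ lies in the closed corners, and these contain no other fixed point. Step 1 follows.

We now have finitely many corners $Q_i$, which we take pairwise disjoint. Co-orient their rays $\Gamma_i,\Sigma_i$ by calling the side of $Q_i$ positive. Define a directed graph on the corners.

- There is an *inner edge* $i\to j$ if a subarc of $\Gamma_i$ lies in $[0,1)\times(0,1)$, in the coordinates of $Q_j$, and has points with $u=0$ and points with $u>0$.
- If there is no inner edge, then near each common point $\Gamma_i$ stays weakly on the negative side of $\Sigma_j$, and so is tangent to it. If the co-orientations agree at one such point, draw an edge $i\to j$. It is a *connection* if $\Gamma_i=\Sigma_j$, and an *outer edge* otherwise.

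Let $\beta=g^s([u_1,u_2]\times\{0\})$ be an arc of $\Gamma_i$. Say that a path *runs along $\beta$ at distance at most $d$* if it is the $g^s$-image of a path in $[u_1,u_2]\times(0,d]$ joining the two vertical sides.

An outer edge $i\to j$ has two properties.

- (O1) $\Sigma_j\not\subset\Lambda$. Indeed, the two rays share some points $y$ and $gy$. If both lay in $\Lambda$, their arcs between these points would coincide by Lemma 1, and so would the rays.
- (O2) There is an arc $\beta\subset\Gamma_i$ such that every path running along $\beta$ closely enough has a subpath as in the definition of an inner edge to $j$.

To prove (O2), take the maximal common subarc of the rays through the point of tangency; it may be a single point. It contains no point together with its image, so it is compact. At its end the co-orientations still agree, and arbitrarily near this end $\Gamma_i$ has points with $u<0$. Let $\beta$ be a short arc from the end to such a point. A path running along $\beta$ has $u>0$ at one end and $u<0$ at the other.

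**Step 2.** *Let $j_1\to\dots\to j_m$ be a sequence of connections, where $m=1$ is allowed. Let $\beta\subset\Gamma_{j_m}$ be a compact arc, and let $v_0,\delta>0$. There are $C>0$ and $\nu>1$ such that for each large $T$ there are an integer $n(T)$ and a compact set $Z_T$ with the following properties.*

- *$Z_T\cap Z_{T'}=\emptyset$ if $T'\ge T+C$.*
- *Every path in $[0,1]\times[v_0,1]\subset\overline Q_{j_1}$ which joins $\{u\le e^{-T-C}\}$ to $\{u\ge\delta\}$ has a subpath in $Z_T$ whose $g^{n(T)}$-image runs along $\beta$ at distance at most $Ce^{-\nu T}$.*

We may take $\delta$ small. The orbit of $x\in(0,\delta]\times[v_0,1]$ then goes through the $m$ corners in turn. It spends times $t_1,\dots,t_m$ in them, with transitions of bounded length, and leaves the last one at a height $H$.

Let $\sigma_l,\mu_l$ be the constants of (1) for the $l$-th corner. Put $a_1=1/\log\sigma_1$ and $a_{l+1}=a_l\log(1/\mu_l)/\log\sigma_{l+1}$. On arrival at a corner, $u$ is at most a constant times the previous exit height. So (1) gives, up to additive constants,
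$$\log\frac1{u(x)}\le\frac{t_1}{a_1}\le\dots\le\frac{t_m}{a_m}\le\frac1\nu\log\frac1H,\qquad \nu=\prod_{l=1}^m\frac{\log(1/\mu_l)}{\log\sigma_l}>1 .$$

In the last corner choose a continuous increasing function $\vartheta$ with $\vartheta(\phi u)=\vartheta(u)+1$. Put $t(x)=n-\vartheta(u(g^nx))$, where $n$ is any moment of the last passage. This function is continuous, and it differs from $\sum t_l$ by a bounded amount. The quotient $\sum t_l/\sum a_l$ is a weighted mean of the numbers $t_l/a_l$. Hence $\Theta=t/\sum a_l$ satisfies
$$\log(1/u(x))\le\Theta(x)+O(1),\qquad \log(1/H)\ge\nu\,\Theta(x)-O(1).$$

Also $\Theta$ is bounded on $\{u=\delta\}$. So along our path $\Theta$ runs through any prescribed bounded neighborhood of $T$, provided $C$ and then $T$ are large. Take $n(T)$ to be the integer part of $T\sum a_l$. Take a subpath on which $n(T)-t(x)$ runs over $[\vartheta(u_1),\vartheta(u_2)]$. It lies in a compact set $Z_T=\{|\Theta-T|\le\mathrm{const}\}$ and has the required image.

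**Step 3.** *No closed walk in the graph consists only of connections, and none contains an inner edge.*

A closed walk of connections would give a Jordan curve in $\Lambda$, contrary to Lemma 1.

Consider a closed walk with an inner edge. Suppose that an inner edge $i\to j$ is followed by connections (possibly none) and then by an outer edge to $l$. Step 2 and (O2), applied to the arc of $\Gamma_i$ which defines the inner edge, give an inner edge $i\to l$. So we may assume that the walk has only inner edges and connections.

Fix an arc for each of its inner edges. For suitable $\delta,v_0$, each arc joins $\{u=0\}$ to $\{u\ge2\delta\}$ inside $\{v\ge2v_0\}$. Take $T$ large. Let $\mathcal P$ consist of the paths in $[0,1]\times[v_0,1]$, in the terminal corners of these edges, which join $\{u\le e^{-T-2C}\}$ to $\{u\ge\delta\}$.

By Step 2 such a path has subpaths in $Z_T$ and in $Z_{T+C}$ whose images run along the next fixed arc at distance $O(e^{-\nu T})$. Since $\nu>1$, both images contain members of $\mathcal P$. Lemma 2 gives $h(f)>0$, a contradiction.

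**Step 4.** *Let $j$ lie on a closed walk. If $\Gamma_i$ meets $(0,\tau]\times[\mu_0,1]\subset\overline Q_j$ for every $\tau>0$, then there is an inner edge from $i$ to a corner of this walk.*

By Step 3 the walk consists of connections and of at least one outer edge. The hypothesis passes backwards across a connection, because $\Gamma_i$ is invariant. So we may assume that the walk arrives at $j$ by an outer edge.

By (O1) and invariance there are points $(0,v_0)$ and $(0,v_1)$ outside $\Lambda$, with $v_0$ as small as we like and $v_1<1$. Take $\delta$ so that $\Lambda$ misses $[0,\delta]\times\{v_0,v_1\}$. After applying a fixed iterate, we see that $\Gamma_i$ has points in $(0,\delta)\times(v_0,v_1)$ with arbitrarily small $u$.

Follow $\Gamma_i$ from such a point towards its fixed point. It must leave this rectangle, and it can do so only through $u=0$ or $u=\delta$. In the first case there is an inner edge $i\to j$. In the second case apply Step 2 to the connections leading to the next outer edge, and then apply (O2).

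**Step 5.** *There is a compact invariant set $K'\subset K$ such that:*

- *for every $\tau$ some $\tau$-return to one of the corners lies, after its first passage, within distance $\tau$ of $K'$;*
- *every backward orbit in $K'$ converges to a fixed point.*

The set $K$ has the first property, and this property passes to nested intersections. By Zorn's lemma there is a minimal compact invariant set $K'\subset K$ which has it.

Let $y\in K'$. By Step 1, $\alpha(y)$ contains a fixed point $p$. Suppose that $\alpha(y)\ne\{p\}$. Then the backward orbit of $y$ makes passages through some corner at $p$ with depths tending to $0$. So $\alpha(y)$ has the first property, and $\alpha(y)=K'\ni y$. By Step 1 the point $y$ is then fixed, a contradiction.

**Step 6.** *The contradiction.*

Take $\tau_k$-returns $\pi_k$ to one corner $c$ as in Step 5, with $\tau_k\to0$. Pass to a subsequence such that, for each corner, the least depth of its entries on $\pi_k$ either tends to $0$ or stays away from $0$. In the first case call the corner *visited*. We claim the following.

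**(†)** *Let $x_k\in\pi_k$ be entries of $Q_j$, other than the initial point, with $x_k\to y$. Then $y\in\Gamma_i$ for some visited corner $i$. Along a subsequence, $x_k$ is preceded on $\pi_k$ by an entry $x_k^-$ of $Q_i$ with $u(x_k^-)\to0$. If $u(y)=0$, there is an edge $i\to j$, and if this edge is not inner then $u(x_k)/u(x_k^-)\to0$.*

Indeed, $y\in K'$ is not fixed, so by Step 5 some $g^{-s}y$ lies on the initial part of a branch. The first passage of $\pi_k$ is long, so $g^{-s}x_k\in\pi_k$ for large $k$. These points are not on the branch, since the initial point of $\pi_k$ is not. So along a subsequence they lie in one corner $Q_i$, at heights $H_k\to0$. Let $x_k^-$ be the entry of this passage. Then $u(x_k^-)\to0$, and $H_k=O(u(x_k^-)^\nu)$ by (1).

Suppose that $u(y)=0$ and that there is no inner edge $i\to j$. Near $y$ the curve $\Gamma_i$ lies in $\{u\le0\}$, while $x_k$ lies on its positive side and has $u>0$. So the co-orientations agree at $y$, and there is an edge. Moreover $u(x_k)=O(H_k)$. This proves (†).

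Consider the graph on the visited corners. Let $S$ be a strongly connected component which receives no edge from the other visited corners. Each corner of $S$ has non-initial entries with depths tending to $0$; for $c$, use the final point. By (†), $S$ contains an edge, so each of its corners lies on a closed walk in $S$.

By Step 3 no inner edge goes from a visited corner into $S$. By Step 4 there is then $\tau>0$ such that no branch of a visited corner meets $(0,\tau]\times[\mu_0,1]$ in a corner of $S$.

Consider the entries of corners of $S$ on $\pi_k$ with depth at most $\tau$. By the first assertion of (†), their depths tend to $0$ uniformly as $k\to\infty$. By the rest of (†), for large $k$ each of them, except possibly the initial point of $\pi_k$, is preceded by another one with strictly greater depth.

Going backwards from any such entry we must therefore reach the initial point, so $c\in S$. Going backwards from the final point, we find that the initial depth is greater than the final depth. This contradicts the definition of a return. ∎

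## 4. The description of periods at the boundary of chaos

**Theorem 2.** *If $f$ is dissipative and $h(f)=0$, then there is $n_0$ such that every $N\in P(f)$ with $N>n_0$ is even and $N/2\in P(f)$.*

*Proof.* First let $f$ preserve orientation. Suppose that there are periods $N_k\to\infty$ with $N_k/2\notin P(f)$. By Lemma 3 there are cycles $O_k$ of these periods which are not sinks. We may assume that they converge to a compact invariant set $K$.

Suppose that $K$ contains a periodic point $z$. It is not a sink. Take $g$ as in Proposition 3. By (∗), for large $k$ the cycles $O_k$ make passages through a corner at $z$, with depths tending to $0$. A full period from such an entry is a return with equal depths, contrary to Proposition 3.

So $K$ has no periodic points, and Proposition 1 gives a contradiction.

If $f$ reverses orientation, apply the result to $f^2$. The large periods of $f^2$ are even. So for large $N$ we have $N\in P(f)$ if and only if $N/2\in P(f^2)$, and the statement for $f$ follows. ∎

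**Theorem 1.** *For a dissipative map $f$ the following statements are equivalent:*

1. *$P(f)$ is finite;*
2. *some iterate of $f$ fixes every chain recurrent point;*
3. *there is $m$ such that, for every embedding $g$ sufficiently $C^1$-close to $f$, all recurrent points of $g$ are fixed by $g^m$.*

*Proof.* Each of statements (2) and (3) implies statement (1). Assume statement (1). By (K), $h(f)=0$.

Choose an even iterate $g_0$ which fixes all periodic points, with positive multipliers at those which are not sinks. Put $g=g_0^2=f^m$, and let $\mathrm{Fix}$ be the set of fixed points of $g$. By Proposition 2 every non-empty compact $g$-invariant set meets $\mathrm{Fix}$.

**Step 1.** *Every $y\in\Lambda\setminus\mathrm{Fix}$ lies on a branch. For each $d>0$ only finitely many branches have diameter greater than $d$.*

The set $\alpha(y)$ contains a fixed point $z$. Arbitrarily small forward invariant sets near $z$ cannot all contain preimages of $y$. So $z$ is not a sink. By (∗), either $y$ lies on a branch of $z$, or its backward orbit makes passages through a corner with depths tending to $0$. Proposition 3 excludes the second case.

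In a local chart, the branches of the fixed points near the center start on the line $v=0$. All but at most two of them end at the next fixed point of this line. Covering $\mathrm{Fix}$ by finitely many small charts gives the second assertion.

For a branch $\Gamma$ let $\omega(\Gamma)$ be the intersection of the closures of its tails. This is an invariant subcontinuum of $\Lambda$.

**Step 2.** *Every non-empty family of branches has a member $\Gamma$ which is disjoint from $\omega(\Gamma')$ for all $\Gamma'$ in the family, including $\Gamma'=\Gamma$.*

First suppose that some branch $\Gamma$ meets $\omega(\Gamma)$. Then distant parts of $\Gamma$ accumulate on its initial part, so they make passages of arbitrarily small depth through a corner adjacent to $\Gamma$.

Such a passage belongs to the forward orbit of a point $y$ of the initial part. A point of the same corner very close to $y$ lies on a passage of still smaller depth, and it later follows the orbit of $y$. This gives $\tau$-returns for all $\tau$, contrary to Proposition 3.

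Now suppose that $\omega(\Gamma')$ contains a point $y\in\Gamma$. Then it contains the fixed point of $\Gamma$. By Lemma 1 it contains the arc of $\Gamma$ between these two points, and by invariance it contains $\overline\Gamma$. So the relation "$\omega(\Gamma')$ meets $\Gamma$" is a strict partial order, and the diameter does not decrease as we go up. By Step 1 the family has a maximal member.

**Step 3.** *Statement (2) holds.*

Suppose that a chain recurrence class $C$ of $g$ is not contained in $\mathrm{Fix}$. Among the branches meeting $C$ choose $\Gamma$ as in Step 2, and let $z\in C$ be its fixed point. Let $Y$ be the union of $C\cap\mathrm{Fix}$, of $\omega(\Gamma)$, and of the closures of all other branches meeting $C$.

By Steps 1 and 2, $Y$ is compact and invariant, $Y\cap\Gamma=\emptyset$, and $C\subset Y\cup\Gamma$. Each component of $Y$ contains a fixed point, so it is invariant. Cut $\Gamma$ at a point $y$ into a closed initial arc $\Gamma_-$, starting at $z$, and a closed tail $\Gamma_+$.

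If one component $Y_0$ of $Y$ contains both $z$ and $\omega(\Gamma)$, then the continua $Y_0\cup\Gamma_-$ and $\Gamma_+\cup\omega(\Gamma)$ intersect in $\{y\}\cup\omega(\Gamma)$. This contradicts Lemma 1.

Otherwise $Y$ is a disjoint union of compact invariant sets $Y_1\ni z$ and $Y_2\supset\omega(\Gamma)$. The compact set $Y_2\cup\Gamma_+$ is mapped into its own interior relative to $Y\cup\Gamma$. It meets $C$ and does not contain $z$. This is impossible, since $g|_C$ is chain transitive.

So the chain recurrent set of $g$, which is also that of $f$, equals $\mathrm{Fix}$.

**Step 4.** *Statement (3) holds.*

Suppose that $f_k\to f$ in $C^1$ and that $g_k=f_k^m$ has a recurrent orbit which is not a fixed point. The chain recurrent set is upper semicontinuous. So, along a subsequence, the closures of these orbits converge to a set $J\subset\mathrm{Fix}$. The steps of the orbits tend to $0$, so $J$ is connected.

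If $J$ is a sink, then $g_k$ is a contraction near $J$, and we have a contradiction. Otherwise $J$ lies locally in center-unstable curves. By Lemma 1 it is a point, or a $C^1$ arc tangent to the center direction. Choose coordinates $(u,v)$ near $J$ in which $Dg$ along $J$ is as close as we like to a diagonal matrix with entries at least $1$ and at most $b$.

Let $x_n$ be the orbit. Each displacement $x_{n+1}-x_n$ is obtained from the previous one by a matrix close to such a diagonal matrix.

- If some displacement lies in a horizontal half-cone, then all later ones lie in it, and $u(x_n)$ is eventually strictly monotone.
- Otherwise all displacements lie in the vertical cone and decay exponentially, so the orbit converges.

In both cases the orbit cannot be recurrent without being fixed. This completes the proof. ∎

*Proof of Corollary 1.* A map as in statement (3) of Theorem 1 has zero entropy. So a map on the boundary of chaos has infinitely many periods.

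By Theorem 2, repeated halving takes every period, through periods, to some $m\le n_0$. For each $m$, the exponents $k$ such that $m2^k$ descends to $m$ in this way form an initial segment of $\{0,1,2,\dots\}$. There are finitely many $m$, and at least one of these segments is infinite. ∎

*Proof of Corollary 2.* If $P(f)$ is infinite, then it contains a cascade. This follows from the preceding argument if $h(f)=0$, and from (K) if $h(f)>0$. By Theorem 1 the maps with finite $P(f)$ form a $C^1$-open set. ∎

*Proof of Corollary 3.* Let $g$ be as in the proof of Theorem 1. Every $\omega$-limit set of $g$ is chain recurrent, so it lies in $\mathrm{Fix}$. An orbit therefore cannot make infinitely many passages through a corner. By (∗) it converges to a fixed point of $g$.

If $p$ is the only periodic point, then every point of $\Lambda$ tends to $p$ in both directions of time. So it is chain recurrent, and hence equal to $p$. ∎
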